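\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Oo}{\mathcal O}
\newcommand{\bfF}{\mathbf F}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\bfZ}{\mathbf Z}
\newcommand{\bfT}{\mathbf T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ov}{\overline}
\newcommand{\Rps}{R^{\rm ps}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Ob}{Ob}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
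\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Residually reducible representations over CM fields]{On the modularity of residually reducible Galois representations over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any CM field and $p$ any prime. We prove that an irreducible, finitely ramified representation $\rho:G_F\to\GL_2(\ov\bfQ_p)$ which is ordinary of regular weight is automorphic whenever its semi-simplified reduction becomes a sum of two distinct characters over $F(\zeta_p)$ (Theorem \ref{main}). This is the analogue over CM fields of the theorem of Skinner and Wiles. Nothing is assumed about Selmer groups, the determinant, or the modularity of the residual representation. The last of these is proved, over a solvable CM extension, using hypergeometric abelian varieties (Proposition \ref{resmod}).
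\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$, an isomorphism $\iota:\ov\bfQ_p\to\mathbf C$ and a totally imaginary CM field $F$. Let $\rho:G_F\to\GL_2(\ov\bfQ_p)$ be continuous, irreducible, finitely ramified and ordinary of regular weight. The conjectures of Fontaine--Mazur and Langlands predict that $\rho$ is \emph{automorphic}, that is, isomorphic to the representation $r_\iota(\pi)$ attached to a regular algebraic cuspidal representation $\pi$ of $\GL_2(\mathbf A_F)$. The purpose of this article is to prove this when $\ov\rho^{\rm ss}|_{G_{F(\zeta_p)}}=\chi_1\oplus\chi_2$ with $\chi_1\ne\chi_2$.

For imaginary quadratic $F$ the problem was studied by Berger and Klosin \cite{BK}, who consider crystalline lifts of $1\oplus\chi$ for certain anticyclotomic $\chi$. Given a Bloch--Kato bound, they show that the Selmer group of $\chi^{-1}$ has a basis of modular extensions. They deduce a lifting theorem under two further hypotheses. Each basis element must have only finitely many lifts to characteristic zero, and either the basis must be unique up to scaling or the Bloch--Kato Selmer group must be killed by a uniformizer. When $p$ splits in $F$ our theorem removes all of these hypotheses (Corollary \ref{corBK}).

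Over totally real fields the corresponding result is due to Skinner and Wiles \cite{SW} when $\chi_1/\chi_2$ cuts out an abelian extension of $\bfQ$ (see also \cite{Pan}). Dotto and Thorne \cite{DT} recently proved it for odd $p$ under the same condition on $\chi_1/\chi_2$ as ours. They obtain residual modularity from holomorphic Eisenstein series and lower the level on Shimura curves, and neither tool exists over a CM field. The lifting theorems available there \cite{ACC,AKT,CN} require $\ov\rho$ to be irreducible. Elliptic curves over imaginary quadratic fields are treated in \cite{CN,OAI}, but an elliptic curve has a representation at every prime, whereas we are given only one.

Our approach has three parts. The first is to find a cusp form congruent to $\rho$. Eisenstein congruences are not enough, since they may produce only torsion classes. Instead we observe that a certain hypergeometric system with parameter $t$ reduces modulo $p$ to the sum of $1$ and the Kummer character of $1-t$, and that every character is a Kummer character after a cyclotomic base change. The system is shown to be automorphic by a chain of congruences, a method which goes back to Darmon \cite{Dar} (see also \cite{GP}).

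The second part is to connect this cusp form to $\rho$. As in \cite{BK}, the two may give different residual extensions, and the reducible locus need not be small. We therefore make a generator $z$ of the ideal of reducibility into a free parameter, and deform representations into a group scheme over the $z$-line. Its fibre at $z=0$ records both extension classes together with a trivialization of their cup product. The Taylor--Wiles method works for this group (Proposition \ref{kill}), so we can travel through the reducible locus instead of avoiding it. We borrow the use of one-dimensional primes and of Grothendieck's connectedness theorem from \cite{SW}. Patched Galois groups and repeated patching appear in \cite{DT}, where the idea of using locally trivial primes is credited to Pan.

The third part carries automorphy along this connection, by the method of Calegari and Geraghty \cite{CG} and Taylor's Ihara avoidance \cite{Tay} in the form given in \cite{ACC}. It needs local-global compatibility at Eisenstein maximal ideals. Away from $p$ this is a theorem of Hevesi \cite{Hev}. At $p$ we adapt \cite[\S5]{ACC}, using ideas and results of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}.

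The second part occupies sections \ref{sdef} and \ref{sconn}, the third sections \ref{sT} and \ref{slift}, and the first section \ref{shyp}. All the assumptions made along the way are removed by base change, and section \ref{smain} contains self-contained statements of the results.

\section{Deformation rings}\label{sdef}

Until Theorem \ref{lift}, $F$ is a CM field of degree $2d$ containing $\mu_p$ (and $\mu_4$ if $p=2$). Thus $F_\infty=F(\mu_{p^\infty})$ is a $\bfZ_p$-extension. Put $\mu=\mu_{p^\infty}(F)$ and write $\epsilon$ for the cyclotomic character. Let $E/\bfQ_p$ be a finite extension with integers $\Oo$, uniformizer $\varpi$ and residue field $\bfF$. We enlarge $E$ without comment.

Fix a semi-simple $\ov\rho:G_F\to\GL_2(\bfF)$ and a finite set $\Sigma$ of finite places containing the set $\Sigma_p$ of places above $p$. Suppose that $\ov\rho$ is unramified outside $\Sigma$ and trivial on the decomposition group $G_v$ for each $v\in\Sigma$.

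\begin{assumption}\label{ass1}
Either (a) $\ov\rho=\chi_1\oplus\chi_2$ with $\chi:=\chi_1/\chi_2\neq1$, or (b) $\ov\rho$ has non-solvable image.
\end{assumption}

Case (b) is needed for the congruences of section \ref{shyp}. Call $g$ \emph{regular} if $\ov\rho(g)$ has distinct eigenvalues. In both cases the image of $\ov\rho$ is generated by regular elements and has no non-trivial $p$-group quotient; in case (b) this follows from Dickson's classification.

For $v\in\Sigma$ we fix generators of the maximal pro-$p$ quotient $G_v(p)$. For $v\nmid p$ they are $\phi_v,u_v$, with the relation $\phi_vu_v\phi_v^{-1}=u_v^{q_v}$. For $v\mid p$ they are $[F_v:\bfQ_p]+2$ Demushkin generators $u_v=\gamma_1,\gamma_2,\dots$, with the relation $\gamma_1^{m_v}[\gamma_1,\gamma_2][\gamma_3,\gamma_4]\cdots=1$, where $m_v=\#\mu_{p^\infty}(F_v)$. In either case $u_v$ corresponds under class field theory to a generator of $\mu_{p^\infty}(F_v)$.

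\subsection{Patched Galois groups}
Fix a non-principal ultrafilter on $\mathbf N$. Limits in $N$ and the words ``almost all $N$'' refer to it. A \emph{Taylor--Wiles datum} $\Omega$ of size $s$ is a sequence of ordered sets $Q_N$, each of $s$ places outside $\Sigma$. We require the places to be unramified of degree one over $\bfQ$, with regular Frobenius, and the norm of the $i$th place to tend to $1$ in $\bfZ_p$. At each place we choose an eigenvalue of $\ov\rho(\Frob)$.

Let $\Gamma_N$ be the quotient of $G_{F,\Sigma\cup Q_N}$ in which $\ker\ov\rho$ is replaced by its maximal pro-$p$ quotient $P_N$. The number of generators of $P_N$ is bounded. So for each $j$ the quotients of $\Gamma_N$ by the $j$th Frattini subgroup of $P_N$ have bounded order, and their ultraproduct is finite. Let $\Gamma=\Gamma_\Omega$ be the inverse limit of these finite groups over $j$. It is topologically finitely generated, and a continuous homomorphism from $\Gamma$ to a finite group is the same as a homomorphism from $\Gamma_N$ given for almost all $N$.

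The group $\Gamma$ carries $\ov\rho$ and $\epsilon$ and receives maps from $G_v(p)$ for $v\in\Sigma$. It contains commuting pairs $\phi_i,\sigma_i$ ($1\le i\le s$), the limits of Frobenius and tame inertia at $Q_N$. If $\Omega'$ is obtained from $\Omega$ by adding places, then $\Gamma_\Omega$ is the quotient of $\Gamma_{\Omega'}$ by the new $\sigma_i$.

Put $\Gamma^1=\ker\epsilon$. Then $\ov\rho(\Gamma^1)=\ov\rho(\Gamma)$, so $\Gamma^1$ is generated by its regular elements. By Chebotarev's theorem, for any regular $g\in\Gamma^1$ we can enlarge $\Omega$ so that the new $\phi_i$ maps to $g$.

\subsection{Selmer groups}
Let $M$ be a finite $\Oo[\Gamma]$-module with Tate dual $M^*$. Let $H^1_\Sigma(M)$ be the group of tuples $(\psi,(m_v)_{v\in\Sigma})$, where $\psi\in Z^1(\Gamma,M)$ and $\psi|_{G_v}=\partial m_v$, modulo the image of $M$. Let $H^1_\Omega(M^*)\subset H^1(\Gamma,M^*)$ consist of the classes trivial on every $\langle\phi_i,\sigma_i\rangle$. The Greenberg--Wiles formula, applied for almost all $N$, gives
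\begin{multline}\label{GW}
\len H^1_\Sigma(M)=\len H^1_\Omega(M^*)-\len H^0(\Gamma,M^*)\\-d\len M+\sum_{i=1}^s\len H^0(\langle\phi_i,\sigma_i\rangle,M^*).
\end{multline}
The same formula holds, with dimensions, for a representation over a local field. To see this, apply \eqref{GW} to a stable lattice modulo the $j$th power of a uniformizer. Each term is $j$ times the corresponding dimension plus $O(1)$, because cocycles are the solutions of a linear system in finitely many unknowns.

Let $\Ob(M)$ be the subgroup of $H^2(G_{F,\Sigma\cup Q_N},\{G_v\}_{v\in\Sigma};M)$ (relative cohomology) consisting of the classes which vanish at $Q_N$. By Poitou--Tate duality it is dual to $H^1_\Omega(M^*)$ for almost all $N$, functorially in $M$.

Since regular elements generate $\Gamma^1$, we may choose $\Omega$ so that every class in $H^1_\Omega(\mu_p)$ vanishes on $\Gamma^1$. This persists when $\Omega$ is enlarged, and \emph{we assume it from now on}. Then $H^1_\Omega(\mu_p)$ is spanned by the Kummer class of a generator $\zeta$ of $\mu$, and $\dim\Ob(\bfF)=1$.

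\begin{lemma}\label{chars}
Let $B'\to B$ be a surjection of finite local $\Oo$-algebras and $\alpha:\Gamma\to B^\times$ a character. For $v\in\Sigma$ let $\alpha'_v:G_v(p)\to B'^\times$ lift $\alpha|_{G_v}$, with $\alpha_v'(u_v)=1$. Then $\alpha$ has a lift to $B'$ restricting to the $\alpha'_v$.
\end{lemma}
\begin{proof}
We may suppose the extension is small. For almost all $N$ there are also local lifts $\alpha'_v$ at $v\in Q_N$. So the obstruction lies in $\Ob(\bfF)$, and its value on the class of $\zeta$ is $\prod_v\alpha'_v(\zeta)$. The factors at $\Sigma$ are trivial by hypothesis. Those at $Q_N$ are trivial for almost all $N$, since there $\zeta$ is a $p^j$th power with $j\to\infty$.
\end{proof}

\subsection{The ideal of reducibility as a parameter}
In case (a), for an $\Oo[z]$-algebra $B$ let $\fh(B)$ be the algebra of matrices
\[
\begin{bmatrix}\alpha+ze&b&e\\ zc&\delta&c\\0&0&\alpha\end{bmatrix},\qquad \alpha,b,c,\delta,e\in B,
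\]
and let $H$ be its group of units, a smooth group scheme over $\Oo[z]$. The upper left block is a homomorphism $\rho:H\to\GL_2$. If $z$ is not a zero divisor, $H(B)$ is the group of pairs $(\rho,\alpha)$ with $\rho_{21}\equiv0$ and $\rho_{11}\equiv\alpha$ modulo $z$. Put $\nu=(\alpha,\det\rho)$ and let $Z\subset H$ be the subgroup $b=c=0$.

In case (b) put $\fh=M_2$, $H=\GL_2$ and $\nu=\det$, and let $Z$ be the diagonal torus.

Write $n=\dim H$ and $\kappa=\dim Z$, so that $(n,\kappa)$ is $(5,3)$ or $(4,2)$. The group $Z$ is smooth and commutative, and $\nu$ maps onto a torus of dimension $\kappa-1$, with Lie algebra $\fa$.

\begin{definition}
In case (a), a \emph{residual point} is a homomorphism $\tau:\Gamma\to H(\bfF)$ at $z=0$ which is trivial on $G_v$ for $v\in\Sigma$, has $(\alpha,\delta)=(\chi_1,\chi_2)$, and for which the classes $b/\delta\in H^1(\Gamma,\chi)$ and $c/\alpha\in H^1(\Gamma,\chi^{-1})$ are both non-zero. In case (b) the only residual point is $\tau=\ov\rho$.
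\end{definition}

If $g$ is regular, any lift of $\tau(g)$ to a complete local ring can be conjugated into $Z$, and $Z$ is then its centralizer. Indeed, by Hensel's lemma some polynomial in the lift is an idempotent conjugate to the matrix unit $E_{22}$.

Let $A$ be a complete Noetherian local $\Oo$-algebra with residue field $\bfF$, equipped in case (a) with $z\in\fm_A$. A \emph{local datum} over $A$ consists of homomorphisms $r_v:G_v\to H(A)$ for $v\in\Sigma$, trivial modulo $\fm_A$, with $\nu(r_v(u_v))=1$. Fix $v_1\in\Sigma$. Let $R(\tau,A)$ be the complete local $A$-algebra which classifies lifts $r$ of $\tau$ together with residually trivial $h_v\in H$ such that $h_{v_1}=1$ and $r|_{G_v}=h_vr_vh_v^{-1}$.

\begin{prop}\label{pres}
Put $g=\kappa s-nd$. Then for some $m\geq 0$,
\[R(\tau,A)\cong A[[X_1,\dots,X_{g+m}]]/(f_1,\dots,f_m).\]
\end{prop}
\begin{proof}
Let $\Gamma$ act on $\fh=\fh(\bfF)$ by conjugation. We claim that $H^0(\Gamma,\fh^*/\fa^*)=0$. In case (a), conjugate a regular element into $Z$. An invariant is then a multiple of the coordinate $e$, and $e$ is not invariant because $c\ne0$. In case (b), a matrix invariant modulo scalars defines an additive character of the image of $\ov\rho$. That character is zero, so the matrix is scalar.

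Hence $H^0(\Gamma,\fh^*)$ has dimension $\kappa-1$, and the space $H^1_\Omega(\fa^*)$, also of dimension $\kappa-1$, injects into $H^1_\Omega(\fh^*)$. Let $m$ be the dimension of the cokernel. By \eqref{GW} the relative tangent space $H^1_\Sigma(\fh)$ has dimension $g+m$.

Consider the obstruction to lifting across a small extension of finite rings. The images of $\phi_i,\sigma_i$ lie in a conjugate of $Z$, so for almost all $N$ there are local lifts at $Q_N$. Thus the obstruction lies in $\Ob(\fh)$. By Lemma \ref{chars} it lies in the kernel of $\Ob(\fh)\to\Ob(\fa)$, which has dimension $m$. As usual this bounds the number of relations.
\end{proof}

\subsection{Unobstructed points}
Let $K$ be $E$ or $\bfF((t))$, and let $\rho:\Gamma\to\GL_2(K)$ be a continuous representation whose characteristic polynomials lift those of $\ov\rho$. Call $\rho$ \emph{large} if its image is Zariski dense in $\PGL_2$. Call it \emph{non-degenerate} if for some regular $\sigma\in\Gamma^1$ the ratio of the eigenvalues of $\rho(\sigma)$ has infinite order.

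\begin{lemma}\label{large}
The representation $\rho$ is large if and only if it is absolutely irreducible and non-degenerate. In case (b) it is large as soon as its projective image is infinite.
\end{lemma}
\begin{proof}
If $\rho$ is large, every open coset in $\Gamma^1$ has dense image. Only finitely many roots of unity have degree at most $2$ over $K$, so $\rho$ is non-degenerate. Conversely, an irreducible $\rho$ with infinite projective image is large or dihedral. The latter is impossible in case (b). In case (a) it forces $\chi=-1$ outside a subgroup of index two, and then every regular element has eigenvalue ratio $-1$.
\end{proof}

We consider two kinds of points $y$:
\begin{itemize}
\item[(i)] a large representation $\Gamma\to\GL_2(K)$, for which we take $\fh=M_2$ and $(n,\kappa)=(4,2)$ in both cases (a) and (b);
\item[(ii)] in case (a), a non-degenerate lift of a residual point to $H(\bfF[[t]])$ with $z=0$.
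\end{itemize}
Call $y$ \emph{unobstructed} if $\dim_KH^1_\Sigma(\fh(K))\le\kappa s-nd$.

\begin{prop}\label{kill}
Any finite set of points of these two kinds becomes unobstructed after enlarging $\Omega$.
\end{prop}
\begin{proof}
The classes in $H^1(\Gamma,\fh^*)$ inflated from $\Gamma/\Gamma^1\cong\bfZ_p$ form a space of dimension $\dim H^0(\Gamma,\fh^*)$. By \eqref{GW} it is enough to remove all other classes from $H^1_\Omega(\fh^*)$. Adding a place with Frobenius $\sigma$ replaces this space by the subspace where $\psi(\sigma)\in(\sigma-1)\fh^*$. So we must prove the following claim.

\emph{If $\psi\in Z^1(\Gamma^1,\fh^*)$ and $\psi(\sigma)$ annihilates the centralizer of $y(\sigma)$ for every regular $\sigma\in\Gamma^1$, then $\psi$ is a coboundary.}

(i) Identify $\fh^*$ with $M_2(K)$ and put $y'=(1+\varepsilon\psi)y$, where $\varepsilon^2=0$. The $\varepsilon$-part of $\tr y'$ vanishes on a coset of $\Gamma'=\Gamma^1\cap\ker\ov\rho$. So the $K$-span of $y'(\Gamma')$ is a proper subalgebra of $M_2(K[\varepsilon])$. It surjects onto $M_2(K)$, hence maps isomorphically to it, and by Skolem--Noether we may assume $\psi|_{\Gamma'}=0$. Then $\psi$ is a homomorphism to the scalars. For regular $\sigma$ we have $\psi(\sigma)\tr y(\sigma h)=0$ for all $h\in\Gamma'$, so $\psi(\sigma)=0$. Therefore $\psi=0$.

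(ii) Put $\Psi=\alpha/\delta$, $\tilde b=b/\delta$, $\tilde c=c/\alpha$ and $\Gamma'=\Gamma^1\cap\ker\Psi$. Choose a regular $\gamma\in\Gamma^1$ with $\Psi(\gamma)$ of infinite order. After conjugating $y$ and changing $\psi$ by a coboundary, we have $y(\gamma)\in Z$ and $\psi(\gamma)=0$. Since $\Gamma/\Gamma'$ is abelian, a cocycle with values in $\Psi^{\pm1}$ which vanishes on $\Gamma'$ and at $\gamma$ is zero. In particular $\tilde b$ and $\tilde c$ are non-zero on $\Gamma'$.

The elements $1$ and $E_{13}$ are central in $\fh$. The values of $\psi$ on them are thus homomorphisms vanishing on regular elements, and so are zero. Let $\psi_b,\psi_c,\psi_\delta$ be the values of $\psi$ on $E_{12},E_{23},E_{22}$. Then $\psi_b$ and $\psi_c$ are cocycles for $\Psi^{-1}$ and $\Psi$.

For regular $\sigma$ the centralizer of $y(\sigma)$ contains the idempotent
\[E_{22}+\frac{bE_{12}+cE_{23}}{\delta-\alpha}+\frac{bc}{(\delta-\alpha)^2}E_{13}.\]
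Take $\sigma=h\gamma^k$ with $h\in\Gamma'$ and $k\equiv1$ modulo the order of $\chi$. The hypothesis becomes
\[
(1-\Psi(\gamma)^k)\psi_\delta(h)+\psi_b(h)\tilde b(h)+\Psi(\gamma)^k\psi_c(h)\tilde c(h)=0.
\]
Varying $k$ gives $\psi_\delta=-\psi_b\tilde b=\psi_c\tilde c$ on $\Gamma'$. The functions $\psi_b,\psi_c,\tilde b,\tilde c$ are additive there, so polarization gives
\[
\big(\psi_b(h)\tilde b(h')+\tilde c(h)\psi_c(h')\big)+\big(\tilde b(h)\psi_b(h')+\psi_c(h)\tilde c(h')\big)=0.
\]
Conjugating $h'$ by $\gamma$ multiplies the two brackets by the distinct scalars $\Psi(\gamma)^{\pm1}$, so both vanish. Hence $(\psi_b,\psi_c)=\lambda(\tilde c,-\tilde b)$ on $\Gamma'$ for some $\lambda\in K$.

The coboundary of the coordinate $e\in\fh^*$ vanishes at $\gamma$ and has $\lambda=1$. Subtracting a multiple of it, we get $\psi|_{\Gamma'}=0$. Then $\psi_b=\psi_c=0$ everywhere. Finally $\psi_\delta$ is now a homomorphism vanishing on regular elements, so $\psi=0$.
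\end{proof}

\begin{cor}\label{regular}
Let $y\supset\fm_A$ be a one-dimensional prime of $R(\tau,A)$ whose associated point is unobstructed. Then $A\to R(\tau,A)_y$ is flat with regular fibres. In particular, if $A$ is normal then so is $R(\tau,A)_y$.
\end{cor}
\begin{proof}
The kernel of the matrix $(\partial f_i/\partial X_j)$ at $y$ is $H^1_\Sigma(\fh(K))$, so this matrix has rank $m$. The fibres of $A\to A[[X]]$ are regular, and near $y$ the $f_i$ form part of a regular system of parameters on each of them.
\end{proof}

\section{Connecting two lifts}\label{sconn}

Let $\Rps=\Rps_\Omega$ be the complete Noetherian local $\Oo$-algebra which classifies two-dimensional determinants \cite{Che} of $\Gamma$ lifting that of $\ov\rho$, together with residually trivial characters $\chi_{v,1},\chi_{v,2}$ of $G_v$ for $v\mid p$. A prime $x$ of $\Rps$ gives a semi-simple representation $\rho_x$ over an algebraic closure of its residue field. Enlarging $\Omega$ embeds $\Spec\Rps$ as a closed subscheme of the new one.

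From now on $\Sigma=\Sigma_p\sqcup\Sigma_0\sqcup\Sigma_\ell$, where $\Sigma_\ell$ is the set of places above a prime $\ell\neq p$ which splits completely in $F$. Let $x_0,x_1$ be $\Oo$-points of $\Rps$ whose representations $\rho_0,\rho_1$ are absolutely irreducible and come from $G_{F,\Sigma_p\cup\Sigma_0}$.

In case (a), diagonalize a regular element and rescale the basis so that the image of $\rho_i$ spans the order $\left[\begin{smallmatrix}\Oo&\Oo\\z_i\Oo&\Oo\end{smallmatrix}\right]$. Here $z_i\in\varpi\Oo$ is non-zero and generates the ideal of reducibility. In case (b), choose the basis so that $\rho_i$ lifts $\ov\rho$, and put $z_i=1$.

\begin{assumption}\label{ass2}
For $i=0,1$ and $v\in\Sigma$ we have $\rho_i|_{G_v}\equiv1\pmod{p^2z_i^2}$.
\end{assumption}

\begin{prop}\label{connect}
For a suitable $\Omega$ there are a one-dimensional prime $y\ni\varpi$ of $\Rps$ and primes $\xi_i\subset y\cap\ker x_i$ $(i=0,1)$ with the following properties.
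\begin{enumerate}
\item The representation $\rho_y$ is large. It is trivial on $G_v$ for $v\in\Sigma_p\cup\Sigma_0$, as are the characters $\chi_{v,j}$ at $y$. At $v\in\Sigma_\ell$ it is unramified with distinct Frobenius eigenvalues.
\item The representation $\rho_{\xi_i}$ is unramified at $\Sigma_\ell$. For $v\in\Sigma_p\cup\Sigma_0$ we have $\rho_{\xi_i}|_{G_v}\cong\rho_i|_{G_v}$, and the characters $\chi_{v,j}$ at $\xi_i$ are those at $x_i$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: local data.} Let $A_\ell$ be the completed local ring of $H^{\Sigma_\ell}$ at the identity over $\bfF$ (with $z=0$). At $\Sigma_\ell$ we always use the universal unramified local datum over $A_\ell$. Put $A^\flat=A_\ell/\varpi$, with the trivial datum at $\Sigma_p\cup\Sigma_0$.

In case (b) put $A_i=A_\ell$, with datum $\rho_i|_{G_v}$ at those places. In case (a) put
\[A_i=A_\ell[[w]]/(zw-z_i^2),\]
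with the datum given by the pair $(\rho_i|_{G_v},\alpha=1)$. This is $H$-valued because $z$ divides $z_i^2$. Explicitly, $e=w(\rho_{11}-1)/z_i^2$ and $c=w\rho_{21}/z_i^2$. We have $\det\rho_i(u_v)=1$ because $1+p^2\Oo$ is torsion free. In both cases $A_i$ is a normal domain, and $A^\flat$ with its datum is the quotient of $A_i$ by $\varpi$ (and $w$).

In case (a), Lemma \ref{chars} lifts the character $(\rho_i)_{11}\bmod z_i$ to a character $\Gamma\to\Oo^\times$ trivial on all $G_v$. This makes $\rho_i$ an $H(\Oo)$-valued representation at $z=w=z_i$. Its reduction is a residual point $\tau_i$. Thus in both cases $x_i$ lifts to a point of $R(\tau_i,A_i)$.

\emph{Step 2: degenerate points are rare.} The constants $O(1)$ below do not depend on $\Omega$ or $\tau$. Let $A$ be $A^\flat$ or $A_i$. We claim that the degenerate one-dimensional primes of $R(\tau,A)/\fm_A$ lie in a closed subset of dimension at most $(\kappa-1)s+O(1)$. Note that $\dim\Hom(\Gamma,\bfF)\le s+O(1)$.

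In case (a) they lie in the locus where $\alpha/\delta=\chi$ on $\Gamma^1$. In its tangent space the entries $\alpha$ and $e$ contribute at most $s+O(1)$ each, and $\alpha/\delta$ contributes at most $1$. The entries $b$ and $c$ contribute $O(1)$, since a cocycle for $\chi^{\pm1}$ vanishes on each $\sigma_i$.

In case (b) they lie, by Lemma \ref{large}, in the locus where $\tr^2/\det$ is constant. Fixing the determinant takes at most $s+O(1)$ equations, and leaves only conjugates of $\ov\rho$. This proves the claim.

Since $g=\kappa s-nd$, we can now fix $\Omega$ so large that every closed subset of $\Spec R(\tau,A)$ of dimension at least $g$ contains a non-degenerate one-dimensional prime above $\fm_A$. Call such primes \emph{nice}.

By Proposition \ref{pres}, a component of $\Spec R(\tau_i,A_i)$ through $x_i$ contains a nice prime $y_i$. Also $R(\tau,A^\flat)$ is a quotient of a complete local domain of dimension greater than $g+m$ by $m$ elements. By Grothendieck's connectedness theorem \cite[Theorem 2.4]{BR}, any two of its components are joined by a chain of components whose consecutive intersections have dimension at least $g$. These intersections contain nice primes.

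\emph{Step 3: varying the residual point.} In case (b) put $\mathcal B=R(\ov\rho,A^\flat)$. In case (a) we construct a Noetherian ring $\mathcal B$ which sees all residual points at once.

Choose $k$ generators of $\Gamma$. Complete the coordinate ring of $H^k$ over $\bfF[z]$ along the ideal $J$ which sets $z=0$ and $(\alpha,\delta)=(\chi_1,\chi_2)$ on each generator. Modulo any power of $J$ the universal matrices generate a solvable torsion group, which is finite. They therefore define a continuous representation of the free profinite group on $k$ letters. Let $\mathcal B$ be the largest quotient over which it factors through $\Gamma$, is trivial at $\Sigma_p\cup\Sigma_0$ and is unramified at $\Sigma_\ell$.

Residual points are closed points of $\Spec\mathcal B$, and $R(\tau,A^\flat)$ is a power series ring (in the $h_v$) over the completion of $\mathcal B$ at $\tau$. The determinant of $\rho$ gives a map $\Rps\to\mathcal B$.

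The variety of residual points is geometrically connected. Indeed, given cocycles $b/\delta$ and $c/\alpha$ vanishing on all $G_v$, the obstruction to finding $e$ is their cup product in relative cohomology. It vanishes at $Q_N$, where both cocycles are coboundaries. So it lies in the line $\Ob(\bfF)$ and defines a single bilinear form. The zero locus of a bilinear form in a product of two projective spaces is connected: it is linear if one factor is a point, and otherwise it is everything or an ample divisor on a variety of dimension at least two. Over the corresponding set of pairs $(b,c)$, the possible $e$ form a bundle of affine spaces.

Together with Step 2, this gives a finite chain of components of $\Spec\mathcal B$ leading from $y_0$ to $y_1$, in which consecutive members share the image of a nice prime.

\emph{Step 4: enlarging $\Omega$.} By Proposition \ref{kill}, enlarge $\Omega$ so that $y_0$, $y_1$ and these finitely many nice primes are unobstructed. By Corollary \ref{regular}, each of them now lies on only one component of $\Spec\mathcal B$. So the whole chain lies in a single component. Let $\eta\in\Spec\Rps$ be the image of its generic point.

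Likewise $y_i$ lies on only one component of $\Spec R(\tau_i,A_i)$, and this component dominates $\Spec A_i$. It contains $x_i$, and it contains the component of $\Spec R(\tau_i,A^\flat)$ through $y_i$. The image $\xi_i$ of its generic point therefore specializes to both $x_i$ and $\eta$, and satisfies (2).

By flatness over $A^\flat$, at $\eta$ the Frobenius elements at $\Sigma_\ell$ have distinct eigenvalues, and $z\ne0$ in case (a). Since both extension classes are residually non-zero, $\rho_\eta$ is absolutely irreducible. As $y_0$ is non-degenerate, $\tr^2/\det$ is non-constant at $\eta$ for some regular $\sigma\in\Gamma^1$. These are open conditions, so they hold at some one-dimensional prime $y\supset\eta$. By Lemma \ref{large}, $\rho_y$ is large. Finally, for an irreducible $\rho$ the condition $\rho(\sigma)=1$ says that $\tr\rho(h\sigma)=\tr\rho(h)$ for all $h$. So the local conditions pass from $\eta$ to $y$.
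\end{proof}

\section{The ring $\bfT$}\label{sT}

\begin{assumption}\label{ass3}
We have $d\ge2$. Every rational prime which lies below $\Sigma$ or ramifies in $F$ splits in some imaginary quadratic subfield of $F$.
\end{assumption}

\subsection{Patched complexes}
Let $U_N^c\subset\GL_2(\widehat\Oo_F)$ consist of the matrices which are upper triangular modulo $v^c$ for $v\mid p$ and modulo $v$ for $v\in\Sigma_0\cup Q_N$. Let $U_N^{c,1}$ be the subgroup where these reductions are unipotent; it is neat for large $c$. Write $X_U$ for the locally symmetric orbifold of level $U$ for $\GL_2$ over $F$. It has dimension $4d-1$. The central subgroup $\mu$ fixes every point of $X_{U_N^c}$, and we divide all stabilizers by it.

Let $T$ be the diagonal torus and $\Lambda=\Oo[[T(\Oo_F\otimes\bfZ_p)/{\rm torsion}]]$. Let $\Delta_N$ be the quotient by $\mu$ of the $p$-part of $\prod_{v\in Q_N}T(k_v)$. The regular ring $S_\infty=\Lambda[[\bfZ_p^{2s}]]$ has dimension $1+4d+2s$ and surjects onto $\Lambda[\Delta_N]$, with kernel tending to zero.

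We use two families $\theta=(\theta_v)_{v\in\Sigma_0}$ of characters of the groups $k_v^\times$. One is the trivial family $1$. The other, $\theta'$, consists of characters of order $p$ (order $4$ if $p=2$). We let ${\rm diag}(a,a')$ act by $\theta_v(a/a')$.

Let $\mathcal H_N$ be the commutative algebra generated by the spherical Hecke operators, the diamond operators, and the operators $U_{v,1},U_{v,2}$ for $v\in\Sigma_p\cup Q_N$. As in \cite[\S\S2.2, 5.5]{ACC}, whose normalizations we follow, these define characters $\chi_{v,1},\chi_{v,2}$ of $F_v^\times$ at those places. Let $\fm$ be the maximal ideal given by $\ov\rho$, by the trivial characters at $p$, and by the chosen eigenvalues at $Q_N$.

Hida theory gives a minimal chain complex $C_N^\theta$ of finite free $\Lambda[\Delta_N]$-modules, in degrees $\ge0$, with
\[
\Hom(C_N^\theta,M)\simeq R\Gamma(X_{U_N^c},M(\theta))^{\rm ord}_{\fm}
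\]
for finite $M$ and large $c$. It need not be bounded, since the level is not neat. We have $C_N^1/\varpi\cong C_N^{\theta'}/\varpi$. By the usual local argument at Taylor--Wiles places (cf.\ \cite[\S6.5]{ACC}, \cite{AKT}), $C_N^\theta\otimes_{\Lambda[\Delta_N]}\Lambda$ is the complex $C^\theta$ with no level at $Q_N$. So the ranks do not depend on $N$.

Taking limits of the matrices of differentials, Hecke operators and homotopies, we obtain complexes $C^\theta_\infty$ over $S_\infty$ with an action of $\prod_N\mathcal H_N$ up to homotopy. They satisfy
\[
C_\infty^1/\varpi\cong C_\infty^{\theta'}/\varpi,\qquad C_\infty^\theta\otimes_{S_\infty}\Lambda\cong C^\theta .
\]
Let $\bfT$ be the image of $\prod_N\mathcal H_N$ in the endomorphisms of the homology, in degrees $\le4d$, of $C^1_\infty$, $C_\infty^{\theta'}$ and $C_\infty^1/\varpi$. It is a finite $S_\infty$-algebra.

\begin{prop}\label{galois}
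There is a finite homomorphism $\Rps\to\bfT^{\rm red}$ which matches Frobenius elements with spherical Hecke operators and is compatible with the $\chi_{v,j}$. The resulting determinant is unramified at $\Sigma_\ell$. On the support of $C^\theta_\infty$, the element $u_v$ for $v\in\Sigma_0$ has eigenvalues $\theta_v(u_v)^{\pm1}$.
\end{prop}
\begin{proof}
Let $c$ grow quickly with $N$, and let $T_N$ be the image of $\mathcal H_N$ acting on
\[M_N=\bigoplus_{j\le N}H^*(X_{U_N^{c,1}},\Oo/\varpi^j)^{\rm ord}_\fm.\]
By the Hochschild--Serre spectral sequence, a sequence of operators killing the $M_N$ is nilpotent in $\bfT$. So $\bfT^{\rm red}$ is a quotient of $\prod_NT_N$.

Hevesi \cite[Theorem 1.6]{Hev} proves the following for any maximal ideal. There are an ideal $I_N\subset T_N$, nilpotent of exponent bounded in terms of $d$, and a determinant of $G_{F,\Sigma_p\cup\Sigma_0\cup Q_N}$ over $T_N/I_N$, whose restriction to each $v\nmid p$ is the one given by the action of the Bernstein centre. At $v\in\Sigma_0$ this says that inertia acts through the two diamond characters. At $v\in Q_N$ it says that the restriction is $\chi_{v,1}\oplus\chi_{v,2}$.

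Every finite continuous quotient of $\bfT^{\rm red}$ is a quotient of $T_N/I_N$ for almost all $N$. So the determinants have a limit on $\Gamma$. At $Q_N$ the two characters are residually distinct, so by Hensel's lemma their values lie in the image of $\Rps$. That image therefore contains the image of $S_\infty$, which gives finiteness.
\end{proof}

Let $\Supp^\theta\subset\Spec\Rps$ be the image of the support of $\bigoplus_{i\le4d}H_i(C_\infty^\theta)$. Call a prime $x$ of $\Rps$ \emph{admissible} if some commutator $\gamma$ of two elements of $\Gamma^1$ has $\tr\rho_x(\gamma)\ne2$, and if for $v\in\Sigma_\ell$ the eigenvalues of $\rho_x(\phi_v)$ are not in the ratio $\ell^{\pm1}$. This is an open condition, and it implies that $\rho_x$ is irreducible. The first requirement holds whenever $\rho_x$ is large.

By Chebotarev's theorem we can find places $v_N$, split completely in any prescribed finite abelian extensions of the first layer of $F_\infty/F$, whose Frobenius elements tend to $\gamma$. Then
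\begin{equation}\label{eis}
\lim(T_{v_N}-2)=\lim(T_{v_N}-q_{v_N}-1)\quad\text{is non-zero at }x.
\end{equation}

\subsection{Boundedness}
The next lemma is a variant of a result in \cite{AKT}.

\begin{lemma}\label{bounded}
The module $H_{4d}(C_\infty^\theta)$ vanishes at every prime above an admissible $x$.
\end{lemma}
\begin{proof}
Fix $N$, a finite coefficient module, and $U=U_N^c$ with $c$ large. By \eqref{eis} it suffices to show that $T_v=2$ on $H^{4d}(X_U)$ whenever $v$ splits completely in a suitable abelian extension of the first layer.

Let $X^{\rm sing}$ be the locus whose stabilizer contains a non-central element of $p$-power order. An orbifold of dimension $4d-1$ whose stabilizers have order prime to $p$ has no cohomology in degree $4d$. So $H^{4d}(X_U)$ injects into $H^{4d}(X^{\rm sing})$.

Stabilizers are abelian, since $U_N^{c,1}$ is neat. Hence a singular point determines a maximal torus $T'$ containing its stabilizer, and $T'$ splits over the first layer. Write $T_v=\pi_{1*}\pi_2^*$, where the fibres of $\pi_1$ are the lines in $k_v^2$. The preimage $\pi_1^{-1}(X^{\rm sing})$ is the disjoint union of the double cover $X'$ given by the two eigenlines of $T'$, and a non-singular part which contributes nothing in degree $4d$.

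The space $X'$ is a finite union of ad\`elic quotients of such tori $T'$. On it, $\pi_2$ is the composite of $\pi_1$ with translation by $(\varpi_v,1)\in T'(F_v)$. If $v$ splits in a sufficiently large ray class field, this element lies in the product of $T'(F)$, the connected group $T'(F\otimes\mathbf R)$, and an open subgroup acting trivially on the space and the coefficients. The translation then acts trivially on cohomology, and $T_v=\pi_{1*}\pi_1^*=2$.
\end{proof}

\subsection{Compatibility at $p$}
Let $\widetilde X$ be a locally symmetric space of neat level, hyperspecial at $\ell$, for the quasi-split unitary group $U(2,2)$ over $F^+$. It has complex dimension $4d$. In terms of Satake parameters at the places of $F^+$ above $\ell$, put
\[D_\ell=\prod_{v\mid\ell}\prod_{i\ne j}(X_{v,i}/X_{v,j}-\ell).\]

\begin{lemma}\label{vanish}
There is a $k$, depending only on $F$, $\ell$ and $\Oo$, with the following property. For every lattice $\mathcal V$ in an algebraic representation, $D_\ell^k$ kills $H^{4d+1}_c(\widetilde X,\mathcal V)$ and the torsion in $H^{4d}(\widetilde X,\mathcal V)$.
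\end{lemma}
\begin{proof}
By Poincar\'e duality it suffices to treat the first group. Here ``bounded'' means bounded in terms of $F$, $\ell$ and $\Oo$. By \cite[\S2.2]{AHTW} there is a non-zero integer $M$, depending only on $d$ and $\ell$, such that a bounded power of $MD_\ell$ kills $H^i_c(\widetilde X,\Oo/\varpi^j)$ for all $i>4d$ and all $j$. In our situation $p\mid M$, so we must remove this factor.

We first do so with $\ov\bfF_p$-coefficients. As in \cite[\S2]{AHTW}, the Mantovan formula of \cite{HL} filters the compactly supported cohomology of the Shimura variety by Newton strata $b$. The ordinary piece lies in degrees $\le4d$. Each other piece is a derived tensor product, over the group $J_b(\bfQ_\ell)$, of the cohomology of an Igusa variety with $R\Gamma_c(\mathcal M_b,\ov\bfF_p)$. Here $\mathcal M_b$ is the local Shimura variety of hyperspecial level, and $D_\ell$ acts through this second factor.

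By \cite[Theorem 1.1]{Kos}, $H^*_c(\mathcal M_b,\ov\bfF_p)$ vanishes after inverting $D_\ell$. It is finitely generated over $J_b(\bfQ_\ell)$ \cite[\S IX.3]{FS}, so a single power of $D_\ell$ kills it. Since $\mathcal M_b$ does not depend on the global level, a bounded power of $D_\ell$ kills $H^i_c(\widetilde X,\bfF)$ for $i>4d$.

The two statements extend to $\mathcal V/\varpi^j$ and $\mathcal V/\varpi$ by the homological spectral sequence of a cover which trivializes the coefficients. Thus $W=H^{4d+1}_c(\widetilde X,\mathcal V)$ satisfies $\varpi^aD_\ell^{k_1}W=0$ and $D_\ell^{k_2}W\subset\varpi W$, with $a,k_1,k_2$ bounded. Take $k=k_1+ak_2$.
\end{proof}

\begin{prop}\label{ord}
Let $x\in\Supp^\theta$ be admissible and let $v\mid p$. Then $\rho_x|_{G_v}$ has a stable line with character $\chi_{v,1}$ and quotient $\chi_{v,2}$.
\end{prop}
\begin{proof}
We follow \cite[\S5.4]{ACC}. The two hypotheses made there on $\fm$, that it is non-Eisenstein and decomposed generic, are replaced by Steps 2 and 3 below.

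Let $\fp\subset\prod_N\mathcal H_N$ be a prime of $\bfT$ above $x$. Say that a sequence of Hecke modules \emph{sees} $\fp$ if every sequence of operators annihilating it lies in $\fp$. The sequence $(M_N)$ does. Suppose a sequence sees $\fp$ and is built by boundedly many extensions from subquotients of direct sums of the terms of finitely many other sequences. Then one of those sees $\fp$, because $\fp$ is prime. For each $N$ we may omit finitely many spherical operators away from $\ell$.

\emph{Step 1: weights and degrees.} For each $N$ choose highly divisible integers $k_\jmath>0$, indexed by the embeddings $\jmath:F\to E$, and $a_0,\dots,a_4$. Put $\lambda_l=(a_l+k_\jmath,a_l-k_\jmath)_\jmath$, a weight which is trivial modulo $\varpi^N$. As in \cite[Lemma 5.4.17]{ACC}, we arrange that $\lambda_l=w_l\cdot\tilde\lambda_l$. Here $\tilde\lambda_l$ is dominant for $U(2,2)$, and $w_l$ is the same $(2,2)$-shuffle, of length $l$, at every real place of $F^+$.

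These conditions define an open cone, so we may also avoid finitely many hyperplanes. Since $d\geq2$, we can thus make the purity condition on weights fail for every proper Levi subgroup of $U(2,2)$ and of $\GL_2$. By Franke's theorem, $H^*(\widetilde X,\mathcal V_{\tilde\lambda_l})[1/p]$ is then cuspidal, and the boundary cohomology for $\GL_2$ with coefficients in $\mathcal V_{\lambda_l}$ is finite.

After passing to a normal subgroup $U'\subset U_N^{c,1}$ at auxiliary places, the cohomology of $X_{U'}$ has that of $(S^1)^{d-1}$ as a tensor factor \cite[Lemmas 5.4.14--5.4.16]{ACC}. So each cohomology group of the other factor appears in a degree divisible by $d$. Ordinary cohomology modulo $\varpi^N$ is independent of the weight, and changing $l$ twists integral cohomology by a character trivial modulo $\varpi^N$. Hence for some $l$ the sequence $H^{(4-l)d}(X_{U'},\mathcal V_{\lambda_l})^{\rm ord}_\fm$ sees $\fp$.

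\emph{Step 2: the boundary.} The boundary of $X_{U'}$ is a torus bundle over a locally symmetric space for $T$. On its Leray spectral sequence $T_v$ acts as $t_1+q_vt_2$, where the $t_i$ are translations. So a bounded power of $T_v-q_v-1$ kills its finite cohomology if $v$ splits in a large enough ray class field. By \eqref{eis}, the interior cohomology $H_!^{(4-l)d}(X_{U'},\mathcal V_{\lambda_l})^{\rm ord}_\fm$ sees $\fp$.

Now twist by a Dirichlet character $\psi$ of large prime order, whose conductor is a prime split in $F$, with $\psi(p)\ne1$ and $\psi(\ell)\ne1$. Then $\ov\psi{}^2$ is non-trivial on $G_v$ for all $v\mid p\ell$.

The Siegel stratum $\widetilde X^P$ is open in $\partial\widetilde X$. So $H^{4d}_c(\widetilde X^P)\to H^{4d}(\widetilde X^P)$ factors through $H^{4d}(\partial\widetilde X)$. At infinite level at $p$, these two cohomologies of $\widetilde X^P$ contain, as compatible direct summands, the parabolic inductions of the corresponding cohomologies for $\GL_2$. The computation of the ordinary part of an induction in \cite[\S5.3]{ACC} is functorial and applies to any bounded below complex of smooth representations. Its $w_l$-graded piece is the ordinary part for $\GL_2$, shifted by $ld$.

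It follows that our twisted interior cohomology is a subquotient of $H^{4d}(\partial\widetilde X,\mathcal V_{\tilde\lambda_l})^{\rm ord}$, with Hecke operators acting through the Satake map as in \cite[Theorem 5.4.3]{ACC}. Let $\tilde\fp$ be the pullback of $\fp$ under this map. Its Hecke polynomials are those of
\[\tilde\rho=(\rho_x\otimes\psi)\oplus(\rho_x\otimes\psi)^{c,\vee}\epsilon^{-3},\]
viewed as a representation of $\prod_NG_F$.

\emph{Step 3: cusp forms.} We have $D_\ell\notin\tilde\fp$. Within each summand of $\tilde\rho$ this is admissibility, and the eigenvalue ratios between the summands are residually $\psi(\ell)^{\pm2}\ne1=\ell$. Apply Lemma \ref{vanish} to the exact sequence
\[H^{4d}(\widetilde X)\to H^{4d}(\partial\widetilde X)\to H_c^{4d+1}(\widetilde X).\]
It shows that the torsion-free quotient of $H^{4d}(\widetilde X,\mathcal V_{\tilde\lambda_l})^{\rm ord}$ sees $\tilde\fp$.

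This module consists of ordinary cusp forms. Their Galois representations are triangular on $G_v$, with diagonal characters $\tilde\chi_1,\dots,\tilde\chi_4$ given by Hecke operators. The resulting identities pass to $\tilde\fp$. Thus $\tilde\rho|_{G_v}$ has semi-simplification $\bigoplus\tilde\chi_j$, and
\begin{equation}\label{flag}
\tr\tilde\rho\big(h(g_1-\tilde\chi_1(g_1))\cdots(g_4-\tilde\chi_4(g_4))\big)=0
\end{equation}
for all $h$ and all $g_j\in G_v$. As computed in \cite[Proposition 5.4.13]{ACC}, two of the $\tilde\chi_j$ are $\chi_{v,1}\psi$ and $\chi_{v,2}\psi$, in this order. The other two reduce to $\ov\psi{}^{-1}$.

\emph{Step 4: separating the summands.} Take $g_0\in G_v$ with $\ov\psi{}^2(g_0)\ne1$. Its eigenvalues show that the constituents of $\rho_x|_{G_v}$ are $\chi_{v,1}$ and $\chi_{v,2}$. The two summands of $\tilde\rho$ are irreducible and non-isomorphic, so the fourfold product in \eqref{flag} acts as zero on each.

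Substitute $g_0$ in the two factors whose characters reduce to $\ov\psi{}^{-1}$. These factors are then invertible on $\rho_x\otimes\psi$. Hence the product of ideals $\ker\chi_{v,1}\cdot\ker\chi_{v,2}$ of the group algebra of $G_v$ kills $\rho_x$. This is impossible for a non-split extension with submodule $\chi_{v,2}\neq\chi_{v,1}$, and the proposition follows.
\end{proof}

\section{A modularity lifting theorem}\label{slift}

\subsection{Local conditions}
Let $\mathbb A$ be the smooth $\Oo$-scheme which assigns a matrix in $\GL_2$ to each chosen generator of $G_v(p)$, for $v\in\Sigma$, and for $v\mid p$ also values of $\chi_{v,1}$ and $\chi_{v,2}$. Let $Y^\theta\subset\mathbb A$ be the reduced closed subscheme on which the relations of the $G_v(p)$ hold together with the following conditions:
\begin{itemize}
\item for $v\mid p$, $u_v$ is unipotent and there is a stable line with character $\chi_{v,1}$ and quotient $\chi_{v,2}$;
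\item for $v\in\Sigma_0$, $u_v$ has eigenvalues $\theta_v(u_v)^{\pm1}$;
\item for $v\in\Sigma_\ell$, $u_v=1$.
\end{itemize}
For $J\subset\Sigma_0$ let $Y_J\subset Y^1$ be the locus where $u_v=1$ for $v\in\Sigma_0\setminus J$ and the eigenvalues of $\phi_v$ are in the ratio $q_v$ for $v\in J$. Then $Y^1=\bigcup Y_J$. The special fibres of $Y^1$ and $Y^{\theta'}$ agree as sets. Those of distinct $Y_J$ share no component, since generically $u_v\neq1$ exactly for $v\in J$.

Let $\mathcal W$ be the completed local ring of $\Oo[[t]]$ at $(\varpi)$. Its residue field is $\bfF((t))$.

\begin{lemma}\label{local}
The schemes $Y^{\theta'}$ and $Y_J$ are flat over $\Oo$, of pure relative dimension $4\#\Sigma+6d$. After base change to $\mathcal W$, each has irreducible completion at any $\bfF((t))$-point which is trivial at $\Sigma_p\cup\Sigma_0$. Each $Y_J$ has irreducible completion at any of its $E$-points.
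\end{lemma}
\begin{proof}
Let $Y$ be one of these schemes. Add the choice of a stable line, with the appropriate eigenvalues, at each place of $\Sigma_p\cup\Sigma_0$ for $Y^{\theta'}$ and of $\Sigma_p\cup J$ for $Y_J$. This gives a proper, surjective, generically finite map $\widetilde Y\to Y$.

Write a triangular matrix, up to scalars, as an affine map $X\mapsto rX+b$. For a fixed line, the relation at $v\mid p$ is the single equation
\[m_vb_1+\sum_{i\ \rm odd}\big((r_i-1)b_{i+1}-(r_{i+1}-1)b_i\big)=0,\qquad r_1=1.\]
This is a quadric of rank at least $6$, and the factor at $v$ has relative dimension $3[F_v:\bfQ_p]+4$. For $\theta'$ and $v\in\Sigma_0$ the equation is $(r_\phi-1)b_u=(\theta'_v(u_v)^2-1)b_\phi$. The remaining factors are smooth. All factors away from $p$ have relative dimension $4$.

So $\widetilde Y$ is a flat local complete intersection with geometrically normal generic fibre and geometrically reduced special fibre. It is therefore normal, and stays so over $\mathcal W$. The fibre of $\widetilde Y\to Y$ over each point in question is a product of points and projective lines. Hence the pullback of $\widetilde Y$ to the completed local ring is normal and connected, and so irreducible.
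\end{proof}

\subsection{Transfer of automorphy}
\begin{prop}\label{transfer}
Suppose Assumptions \ref{ass1}, \ref{ass2} and \ref{ass3} hold. Suppose that $x_0$ comes from an $\iota$-ordinary cuspidal $\pi$ which contributes to $C^1$, and that $\rho_0$ is large. Suppose that $\rho_1$ is ordinary of regular weight $\lambda$, with characters given by $x_1$. Then $\rho_1$ is automorphic of weight $\lambda$.
\end{prop}
\begin{proof}
Take $y,\xi_0,\xi_1$ from Proposition \ref{connect}. Enlarge $\Omega$ so that $\rho_0$ and $\rho_y$ are unobstructed as points of kind (i). Both $x_0$ and $y$ are admissible; for $x_0$ this uses that $\pi_v$ is generic at $v\mid\ell$.

Let $B_{x_0}$ be the completion of $\Rps$ at $x_0$, an $E$-algebra. Realize $\rho_y$ over $\bfF[[t]]$, and let $B_y$ be the completion of $\Rps[[t]]$ at the kernel of the map to $\bfF[[t]]$, a $\mathcal W$-algebra.

For $u\in\{x_0,y\}$ the determinant over $B_u$ comes from a representation \cite[Theorem 2.22]{Che}. Adjoin a framing at each $v\in\Sigma$, modulo common scalars. This gives a power series ring $B_u^\square$ over $B_u$ in $4\#\Sigma-1$ variables, with a map $\Spec B^\square_u\to\mathbb A$. The relative tangent space embeds in $H^1_\Sigma(M_2(K))$. So $B_u^\square$ is a quotient of
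\[\widehat\Oo_{\mathbb A,u}[[X_1,\dots,X_{2s-4d}]],\]
where $\mathbb A$ is taken over $E$ or $\mathcal W$. Let $M^\theta_u$ and $M_{J,u}$ be the preimages of $Y^\theta$ and $Y_J$ in the spectrum of this ring.

By Propositions \ref{galois} and \ref{ord}, the preimage of $\Supp^\theta$ in $\Spec B_u^\square$ lies in $M_u^\theta$. Put $D=2s+2d+2$. By Lemma \ref{local}, the preimage of a $D$-dimensional irreducible subset of $\Spec\Rps$ through $u$ has the same dimension as $M^\theta_u$. Hence near $u$ the set $\Supp^\theta$ has dimension at most $D$, and near $y$ its special fibre has dimension at most $D-1$. Define the $D$-dimensional cycle
\[e^\theta=\sum_{i<4d}(-1)^i[H_i(C_\infty^\theta)],\]
pushed forward to a neighbourhood of $x_0$ and $y$ in $\Spec\Rps$.

\emph{At $x_0$.} Complete $C^1_\infty$ at the prime of $S_\infty$ below $x_0$, and take the summand belonging to $x_0$. Its fibre is the part of ordinary homology, in characteristic zero and in the weight of $\pi$, with the eigenvalues of $\pi$. This is non-zero. It is cuspidal because $\rho_0$ is irreducible, so it lies in degrees $d,\dots,3d-1$.

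By \cite[Lemma 6.2]{CG}, the homology of the summand has codimension at most $2d-1$, and in case of equality it lies in a single degree. Since $\dim S_\infty-(2d-1)=D$, equality holds. So some component $\mathcal D\ni x_0$ has non-zero multiplicity in $e^1$.

By Lemma \ref{local}, the preimage of $\mathcal D$ contains a non-empty $M_{J,x_0}$. The scheme $Y_J$ is stable under conjugation at each place. So by Proposition \ref{connect}(2), $M_{J,x_0}$ contains the preimage of $\xi_0$. Thus $\xi_0\in\mathcal D$, and hence $y\in\mathcal D$.

\emph{At $y$.} By Lemma \ref{local}, the flat pullbacks of $e^1$ and $e^{\theta'}$ have the form $\sum n_J[M_{J,y}]$ and $n'[M^{\theta'}_y]$. We have just seen that some $n_J\ne0$.

By Lemma \ref{bounded} and the long exact sequence for multiplication by $\varpi$, the intersection of $e^\theta$ with the divisor of $\varpi$ near $y$ is the $(D-1)$-cycle $\sum_{i\le4d}(-1)^i[H_i(C^\theta_\infty/\varpi)]$. This does not depend on $\theta$. Therefore
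\[\sum_Jn_J[M_{J,y}/\varpi]=n'[M^{\theta'}_y/\varpi].\]
The cycles $[M_{J,y}/\varpi]$ are effective and non-zero, and they have no common components. Their sum has the same support as $[M_y^{\theta'}/\varpi]$. So $n'\ne0$, and then every $n_J\ne0$.

Thus the preimage of $\Supp^1$ is all of $M^1_y$. By Assumption \ref{ass2} and ordinarity, the local representations of $\rho_1$ define a point of $Y^1$. So $M^1_y$ contains the preimage of $\xi_1$. Hence $\xi_1$, and with it $x_1$, lies in $\Supp^1$.

\emph{At $x_1$.} The prime of $S_\infty$ below $x_1$ comes from a locally algebraic character of $\Lambda$ of weight $\lambda$. By Nakayama's lemma and Hida's control theorem \cite[\S5.2]{ACC}, the eigenvalues of $\rho_1$ occur in characteristic zero cohomology of weight $\lambda$. They are cuspidal because $\rho_1$ is irreducible.
\end{proof}

We now drop the standing assumptions. Below, a \emph{solvable} extension means a tower of solvable Galois extensions. We use solvable base change and descent between CM fields \cite[Proposition 6.5.13]{ACC}, which apply as long as the Galois representation stays irreducible. Base change preserves $\iota$-ordinarity \cite[Lemma 5.7]{Ger}.

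\begin{thm}\label{lift}
Let $F$ be a CM field. Let $\rho:G_F\to\GL_2(\ov\bfQ_p)$ be large, finitely ramified and ordinary of regular weight $\lambda$. Suppose that $\ov\rho^{\rm ss}|_{G_{F(\zeta_p)}}$ is a sum of two distinct characters or has non-solvable image. Suppose there is an $\iota$-ordinary regular algebraic cuspidal $\pi$ such that $r_\iota(\pi)$ is large and $\ov{r_\iota(\pi)}{}^{\rm ss}\cong\ov\rho^{\rm ss}$. Then $\rho$ is automorphic of weight $\lambda$.
\end{thm}
\begin{proof}
Adjoin $\mu_p$ (or $\mu_4$). Assumption \ref{ass1} then holds; for $p=2$ note that $\chi$ has odd order. Put $\rho_0=r_\iota(\pi)$ and $\rho_1=\rho$, and define $z_0,z_1$ as in section \ref{sconn}. Let $\Sigma_0$ be the set of places away from $p$ where $\rho$ or $\pi$ ramifies.

By \cite[Lemma 4.1.2]{CHT} there is a solvable CM extension over which the following hold: $\rho_i\equiv1\pmod{p^2z_i^2}$ at the places above $\Sigma_p\cup\Sigma_0$; the characters $\chi_{v,j}$ of $\pi$ are trivial modulo $p^2$; and $\pi$ has Iwahori-fixed vectors above $\Sigma_0$. Adjoin imaginary quadratic fields as in \cite[\S6.5]{ACC} to obtain Assumption \ref{ass3}. Choose all these extensions linearly disjoint from the field cut out by the $\rho_i\bmod p^2z_i^2$. Then the image of $\ov\rho$ and the orders spanned by the $\rho_i$ do not change.

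Finally, take for $\ell$ a large prime which splits completely in the field now cut out by the $\rho_i\bmod p^2z_i^2$. Apply Proposition \ref{transfer} and descend.
\end{proof}

\section{Modularity of residual representations}\label{shyp}

Let $m$ be divisible by at least two primes, and let $F$ be a CM field containing $\mu_m$. For a complex character $a$ of $\mu_m$ write $\mathcal K_a(f)$ for the Kummer sheaf, or Kummer character, attached to $f^{1/m}$. For non-trivial $a,b$ and $t\in F\setminus\{0,1\}$ put
\[
V_{a,b}(t)=H^1_c\Big(\mathbf A^1_{\ov F}\setminus\{0,1,t\},\ \mathcal K_a\Big(\frac x{x-t}\Big)\otimes\mathcal K_b(1-x)\Big),
\]
with coefficients in $\ov\bfQ_q\cong\mathbf C$ for any prime $q$.

We recall some classical facts about Euler's hypergeometric integral (see \cite{DM}). The sheaf is ramified at all four punctures. So $V_{a,b}(t)$ is a two-dimensional summand of $H^1$ of a Kummer cover of the line. It is the compatible system of an abelian variety $A_t$ of dimension $[\bfQ(a,b):\bfQ]$, with an action of the field $\bfQ(a,b)$. As $t$ varies, the local monodromies at $0,1,\infty$ have eigenvalues
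\begin{equation}\label{mono}
(1,1),\qquad(1,b/a),\qquad(a,b^{-1}),
\end{equation}
where characters are evaluated at a suitable generator of $\mu_m$.

Write $\ov a,\ov b$ for the reductions modulo the maximal ideal of $\ov\bfZ_q$. If $\ov b\ne1$, then $H^1_c$ commutes with reduction, so $\ov V_{a,b}$ depends only on $(\ov a,\ov b)$.

\begin{lemma}\label{reduction}
Suppose $\ov b\ne1$.
\begin{enumerate}
\item If $\ov a=1$, then $\ov V_{a,b}(t)\cong1\oplus\mathcal K_{\ov b}(1-t)$.
\item Suppose $\ov a\ne1$. If $q\ge5$, or if $\ov a\ov b$ and $\ov b/\ov a$ both have order divisible by a prime $\ge7$, then the geometric monodromy group of $\ov V_{a,b}$ is not solvable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The sheaf $\mathcal K_{\ov b}(1-x)$ has no compactly supported cohomology on $\mathbf A^1\setminus\{1\}$. By excision, $\ov V_{a,b}(t)$ is the sum of its stalks at $0$ and $t$.

(2) If the monodromy were reducible, some product of one eigenvalue from each pair in \eqref{mono} would equal $1$. These products are $\ov a^{\pm1}$ and $\ov b^{\pm1}$, so it is irreducible. In particular it is not cyclic, and the unipotent monodromy at $0$ is non-trivial. By Dickson's classification, a solvable such group has projective image $A_4$ or $S_4$ with $q=3$, or is dihedral with $q=2$. The hypothesis excludes the first case. It also excludes the second, since the group is then generated by two elements of odd order.
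\end{proof}

\begin{lemma}\label{toric}
Let $t$ be sufficiently close to $0$ at every $v\mid m$. Then every member of $V_{a,b}(t)$ is large, and for $q\mid m$ it is ordinary of weight $0$. If one member is automorphic of weight $0$, then all are, and the automorphic representation is ordinary for every $q\mid m$ and every isomorphism $\ov\bfQ_q\cong\mathbf C$.
\end{lemma}
\begin{proof}
The argument just given shows, in characteristic zero, that the monodromy at $0$ is a non-trivial unipotent on every conjugate of $V_{a,b}$. So $A_t$ degenerates to a torus at $t=0$. By Zarhin's trick the family maps to a Siegel moduli space, and $t=0$ goes to the zero-dimensional cusp of the minimal compactification over $\bfZ$ \cite[Chapter V]{FC}. A parameter $v$-adically close to $0$ has the same reduction there. So $A_t$ has potentially totally toric reduction at each $v\mid m$.

For $v\mid q$ this gives ordinarity. For $v\nmid q$ it gives a non-trivial unipotent element in the image, which with Faltings' semi-simplicity theorem gives largeness. If the system comes from $\pi$, then by Varma's semi-simple local-global compatibility \cite{Var} and genericity, $\pi_v$ is a twist of the Steinberg representation for each $v\mid m$. In weight $0$ this implies ordinarity \cite[Lemma 5.6]{Ger}.
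\end{proof}

\begin{lemma}\label{chain}
Let $m=m_0r$ with $r\ge7$ a prime not dividing $m_0$. Let $a,b,a',b'$ be non-trivial characters of order dividing $m_0$. Let $u\in F^\times$ be an $m$th power in $F_v$ for all $v\mid m$. Then there is a $t$ as in Lemma \ref{toric}, with $1-t\in uF^{\times m}$, such that $V_{a,b}(t)$ is automorphic of weight $0$ if and only if $V_{a',b'}(t)$ is.
\end{lemma}
\begin{proof}
Let $\omega$ be a character of order $r$, and consider the chain
\[(a,b),\quad(a\omega,b\omega^2),\quad\dots,\quad(a'\omega,b'\omega^2),\quad(a',b').\]
In the middle we change the $q$-primary parts of the two characters, one prime $q\mid m_0$ at a time. Consecutive systems are congruent at $r$ or at $q$. By Lemma \ref{reduction}(2), their common reduction has non-solvable geometric monodromy.

This remains so on the cyclic cover $1-t=uX^m$. By Hilbert irreducibility with weak approximation, there is an $X\in F$ for which $t$ is close to $0$ at all $v\mid m$ and these finitely many residual representations of $G_F$ have non-solvable image. Now apply Theorem \ref{lift} and Lemma \ref{toric} at each step.
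\end{proof}

\begin{prop}\label{resmod}
Let $F$ be a CM field containing $\mu_p$, and let $\chi:G_F\to\ov\bfF_p^\times$ be non-trivial. There are a solvable CM extension $F'/F$ with $\chi|_{G_{F'}}\ne1$ and an $\iota$-ordinary cuspidal $\pi$ of weight $0$ over $F'$, such that $r_\iota(\pi)$ is large and has semi-simplified reduction $1\oplus\chi$.
\end{prop}
\begin{proof}
Let $n$ be the order of $\chi$. We take $a$ of order $p$, $b$ of order $n$, and $u$ with $\mathcal K_{\ov b}(u)=\chi$. By Lemma \ref{reduction}(1), it suffices to make $V_{a,b}(t)$ automorphic for some $t$ as in Lemma \ref{chain}.

Since $[F(\mu_n):F]<n$, the character $\chi$ stays non-trivial over $F(\mu_n)$. It also stays non-trivial when we adjoin roots of unity of sufficiently large prime order.

\emph{Suppose $n$ is odd.} Take $m_0={\rm lcm}(10,p,n)$ and $r$ large, and adjoin $\mu_m$ to $F$. Adjoining $\mu_5$ is a $2$-extension, so $\chi$ remains non-trivial.

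Apply Hilbert irreducibility to $X_0(5)$. It gives an elliptic curve over $F^+$, potentially multiplicative above $5$, with two properties. Its mod $3$ image over $F(\zeta_3)$ is ${\rm SL}_2(\bfF_3)$, and the square $\chi'$ of its isogeny character is non-trivial on $G_F$. This curve is modular by \cite[Theorem 3]{FLHS}. A twist of its base change to $F$ is an ordinary cusp form with large $5$-adic image and reduction $1\oplus\chi'$.

Take $a'$ of order $5$ and $b'$ of order $2$. As $n$ is odd, Kummer theory provides $u$ with $\mathcal K_{\ov b}(u)=\chi$ and $\mathcal K_{b'}(u)=\chi'$. Pass to a solvable CM extension over which $u$ is locally an $m$th power above $m$ and $\chi,\chi'$ stay non-trivial. Take $t$ from Lemma \ref{chain}. By Lemma \ref{reduction}(1) and Theorem \ref{lift} at the prime $5$, the system $V_{a',b'}(t)$ is automorphic. Hence so is $V_{a,b}(t)$.

\emph{Suppose $n$ is even.} Take distinct large primes $q,q',r$, put $m_0=pnqq'$, and adjoin $\mu_m$. Take $a'$ of order $q$ and $b'$ of order $q'$. Choose $u$ with $\mathcal K_{\ov b}(u)=\chi$ and $\chi':=\mathcal K_{b'}(u)\ne1$, and extend $F$ and choose $t$ as before.

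At the prime $q$, the system $V_{a',b'}(t)$ reduces to $1\oplus\chi'$ with $\chi'$ of odd order. By the odd case, Theorem \ref{lift} and descent, it is automorphic. Hence so is $V_{a,b}(t)$.
\end{proof}

\section{Main result}\label{smain}

We recall the meaning of ordinarity. Let $\lambda=(\lambda_{\jmath,1}\ge\lambda_{\jmath,2})_\jmath$ be a family of integers indexed by the embeddings $\jmath:F\to\ov\bfQ_p$. A representation $\rho$ is \emph{ordinary of regular weight} $\lambda$ if for each $v\mid p$
\[
\rho|_{G_v}\cong\begin{bmatrix}\chi_{v,1}&*\\0&\chi_{v,2}\end{bmatrix},
\]
where on an open subgroup of $\Oo_{F_v}^\times$ the two characters are $\prod_\jmath\jmath(x)^{-\lambda_{\jmath,2}}$ and $\prod_\jmath\jmath(x)^{-\lambda_{\jmath,1}-1}$. The products run over the embeddings inducing $v$.

\begin{thm}\label{main}
Let $F$ be a CM field, $p$ a prime and $\iota:\ov\bfQ_p\to\mathbf C$ an isomorphism. Let $\rho:G_F\to\GL_2(\ov\bfQ_p)$ be continuous and irreducible. Assume that
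\begin{enumerate}
\item $\rho$ is unramified outside finitely many places;
\item $\rho$ is ordinary of regular weight;
\item $\ov\rho^{\rm ss}|_{G_{F(\zeta_p)}}$ is a sum of two distinct characters.
\end{enumerate}
Then $\rho\cong r_\iota(\pi)$ for a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2(\mathbf A_F)$.
\end{thm}
\begin{proof}
If $\rho$ is induced from a character, that character is de Rham, and the theorem follows from class field theory and automorphic induction. Otherwise $\rho$ is large, because regularity excludes a finite projective image. So $\rho$ is irreducible on every open subgroup, and it suffices to prove automorphy over a solvable CM extension.

Apply Proposition \ref{resmod} over $F(\zeta_p)$ to the ratio of the two characters in (3). After twisting by a character of finite order, the resulting cusp form has the same semi-simplified reduction as $\rho|_{G_{F'}}$. Theorem \ref{lift} now applies.
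\end{proof}

\begin{cor}\label{corBK}
Let $F$ be imaginary quadratic and let $p>3$ split in $F$. Let $\chi:G_F\to\ov\bfF_p^\times$ restrict to $\ov\epsilon$ and $\ov\epsilon^{-1}$ on the two inertia groups above $p$. Let $\rho$ be irreducible and finitely ramified, with $\ov\rho^{\rm ss}=1\oplus\chi$. Suppose that at each place above $p$ it is crystalline, with Hodge--Tate weights differing by at most $p-2$. Then $\rho$ is automorphic.
\end{cor}
\begin{proof}
Since $p>3$, the character $\chi$ is not a power of $\ov\epsilon$. By Fontaine--Laffaille theory the two weights at each place are distinct. In this range an irreducible crystalline representation of $G_{\bfQ_p}$ with distinct weights has irreducible reduction. So $\rho$ is ordinary, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}
The characters considered in \cite[\S8]{BK} are of this kind. So for split $p$ the two lifting theorems there hold with no Bloch--Kato bound, no finiteness assumption on the set of lifts, and no hypothesis on the Selmer group or its modular basis.
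\end{rem}

\begin{rem}
Theorem \ref{main} assumes no relation between the weights at conjugate embeddings. It therefore implies one: by purity of the weights of cusp forms, $\lambda_{\jmath,1}-\lambda_{\jmath,2}$ takes the same value at $\jmath$ and at its complex conjugate.
\end{rem}

\begin{rem}
We do not treat the case in which the two characters agree over $F(\zeta_p)$. There are then no Taylor--Wiles places with regular Frobenius, and we have no bound on the ranks of the complexes $C_N^\theta$.
\end{rem}

\end{document}
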